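\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\VV}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\lag}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Center-stable manifolds of multi-solitons]{Center-stable manifolds of multi-solitons for Klein--Gordon equations in the full subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nonlinear Klein--Gordon equation in any dimension, for a class of energy-subcritical nonlinearities that includes every focusing subcritical power $p>1$. Take any well-separated sum of nondegenerate solitons with distinct velocities. We prove that the nearby data whose solutions stay close to the multi-soliton family form a $C^1$ manifold in the energy space, of codimension equal to the total Morse index. On this manifold the multi-soliton is orbitally stable, and each soliton has an asymptotic mean velocity. Nothing is assumed about internal modes, threshold resonances, radial symmetry, or the sign of the nonlinearity. The main tool is an almost-monotonicity formula for the momentum in a moving half-space, proved by a maximum principle for a potential of the stress-energy tensor.
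\end{abstract}
\maketitle

\section{Introduction}

We study real solutions of
\begin{equation}\label{KG}
u_{tt}-\Delta u+u=f(u),\qquad x\in\R^d,\quad d\ge1,
\end{equation}
with $\vec u=(u,u_t)$ in $\HH=H^1\times L^2$. The norm of $\HH$ is written $\|\cdot\|$. We assume
\begin{equation}\label{F}
f\in C^1(\R),\qquad f(0)=0,\qquad |f'(s)|\le C(|s|^\alpha+|s|^{p-1}),
\end{equation}
where $0<\alpha\le\min(1,p-1)$ and $(d-2)p<d+2$.

A \emph{bound state} is a solution $Q\in H^1\setminus\{0\}$ of $-\Delta Q+Q=f(Q)$. It is \emph{nondegenerate} if the kernel of $\LL=-\Delta+1-f'(Q)$ comes from the symmetries:
\[
\ker\LL=\{(\Omega x+a)\cdot\nabla Q:\ \Omega\in\mathfrak{so}(d),\ a\in\R^d\}.
\]
For $f(u)=|u|^{p-1}u$ this holds for the ground state, for every subcritical $p$ \cite{Kw,We}. Nonradial sign-changing examples are given in \cite{AMW}.

\subsection{Previous results}
Nakanishi and Schlag \cite{NS}, extending the radial result of Bates and Jones \cite{BJ}, treated \emph{one} soliton. They assume $\ker\LL=\operatorname{span}\nabla Q$ and $f\in C^2$ with subcritical growth exponent $p\ge2$, which forces $d\le5$. They construct a Lipschitz center-stable manifold, prove orbital stability on it, and show that all other nearby solutions leave. The manifold is of class $C^1$, with H\"older derivative, under an additional H\"older condition on $f''$.

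Solutions converging to a sum of several solitons were constructed by C\^ote and Mu\~noz \cite{CMu} and by C\^ote and Martel \cite{CM}. The best results we know on the dynamics near such sums are the following two.
\begin{itemize}
\item Chen and Jendrej \cite{CJ} treat $d=3$, $f(u)=u^3$ and ground states. They construct a Lipschitz center-stable manifold and prove scattering on it. They use Strichartz estimates for moving potentials, which require that $\LL$ have no internal mode and no threshold resonance.
\item Yuan \cite{Yu} treats $d=1$ under the condition $sf(s)\le2\int_0^sf$ for small $s$. This condition excludes all focusing pure powers. He shows that the unstable components of the data can be chosen so that the solution stays close to the multi-soliton. His theorem does not address uniqueness or regularity of this choice.
\end{itemize}

\subsection{The result}
Fix $N\ge1$, nondegenerate bound states $Q_1,\dots,Q_N$, distinct velocities $v_j\in\R^d$ with $|v_j|<1$, and $\kappa>0$. Translate $Q_j$ so that $\int xQ_j^2=0$. Let $K_j$ be the number of negative eigenvalues of $\LL_j=-\Delta+1-f'(Q_j)$, with multiplicity, and let $K=\sum K_j$. Put $\gamma_j=(1-|v_j|^2)^{-1/2}$. Let $\Lambda_j$ be the matrix that multiplies $v_j$ by $\gamma_j$ and fixes $v_j^\perp$. For $\theta=(O_j,y_j)_j\in(SO(d)\times\R^d)^N$ set
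\[
\xi_j=O_j\Lambda_j(x-y_j),\qquad q_j=Q_j(\xi_j),\qquad S_j=(q_j,-v_j\cdot\nabla q_j),\qquad S(\theta)=\sum_jS_j .
\]
Let $\cS$ be the set of all $S(\theta)$. A solution is \emph{$\delta$-trapped} if it exists for all $t\ge0$ and $\dist_\HH(\vec u(t),\cS)\le\delta$ for all $t\ge0$.

We use the separation condition of \cite{CJ}. We write $\theta\in\Theta(L)$ if
\begin{equation}\label{sep}
|y_j-y_k+t(v_j-v_k)|\ge L+\kappa t\qquad\text{for all }t\ge0,\ j\ne k .
\end{equation}
For such $\theta$, the linearized flow gives an explicit splitting $\HH=\HH^{cs}\oplus\{Y_b:b\in\R^K\}$ into a center-stable space and the span of the growing modes. It is defined in Section~\ref{s:mod}.

\begin{thm}\label{main}
Assume \eqref{F}. There are $\delta,r,c,C,L_0>0$, depending only on $d,f,\kappa$ and the $Q_j,v_j$, with the following property. For all $L\ge L_0$ and $\theta^0\in\Theta(L)$ there is a $C^1$ map
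\[
g:\{\psi\in\HH^{cs}:\|\psi\|<r\}\to\{b\in\R^K:|b|<r\}
\]
such that:
\begin{enumerate}
\item[(a)] For $\|\psi\|<r$ and $|b|\le2r$, the solution with data $S(\theta^0)+\psi+Y_b$ is $\delta$-trapped if and only if $b=g(\psi)$. Otherwise it leaves the $\delta$-neighborhood of $\cS$ in finite positive time.
\item[(b)] If $b=g(\psi)$, there is a $C^1$ path $\theta(t)$ such that for all $t\ge0$
\[
|b|+|\theta(0)-\theta^0|+\|\vec u(t)-S(\theta(t))\|+\sum_j\big(|\dot y_j-v_j|+|\dot O_j|\big)\le C\big(\|\psi\|+e^{-cL}\big).
\]
\item[(c)] $\|Dg(\psi)\|\to0$ as $\|\psi\|+1/L\to0$, uniformly in $\theta^0$.
\item[(d)] For the solutions in (b), $\lim_{t\to\infty}y_j(t)/t$ exists for each $j$.
\end{enumerate}
\end{thm}

For $N=1$ condition \eqref{sep} is empty and we may let $L\to\infty$. Then $g(0)=0$ and $Dg(0)=0$.

\begin{cor}\label{inv}
Let $r_1$ be small and $L_1$ large. Let $\mathcal M$ be the union of the forward orbits of all $\delta$-trapped solutions with $\dist(\vec u(0),S(\Theta(L_1)))<r_1$. Then $\mathcal M$ is a $C^1$ submanifold of $\HH$ of codimension $K$, invariant under the forward flow and under translations.
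\end{cor}

Thus the manifold, the stability statement and the exit statement of \cite{NS} hold for any number of solitons, with no spectral assumption beyond nondegeneracy. For focusing pure powers and $N\ge2$, this extends the case $(d,p)=(3,3)$ of \cite{CJ} to all $d$ and all subcritical $p>1$. It removes the sign condition of \cite{Yu} and adds uniqueness and regularity. Even for $N=1$, it extends \cite{NS} to $1<p<2$, to $d\ge6$ and to nonradial states, and it gives a $C^1$ manifold for $C^1$ nonlinearities.

We do not claim scattering on the manifold. We also do not extend two further assertions of \cite{NS}: local Lorentz invariance and the H\"older exponent of $Dg$.

\subsection{Method}
As in Martel--Merle--Tsai \cite{MMT} and in \cite{Yu}, we control the exchange of momentum between solitons by a monotonicity formula. For focusing $f$, the usual virial computation leaves an error of size $t^{-1}\int|u|^{p+1}$ in the region between the solitons. It has the wrong sign, and no decay is available to make it integrable.

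There are two new ingredients. In Section~\ref{s:mono} we write the momentum in a moving half-space as the time derivative of a potential, the analogue of the Airy stress function. We prove that this potential is almost convex by a touching argument, in the spirit of viscosity solutions \cite{CIL}. At a touching point the field is necessarily very small, so the bad term is negligible there. In Section~\ref{s:cro} we use the Crofton formula of hyperbolic geometry (see \cite{Sa}) to combine half-space momenta into one Lyapunov functional, in any dimension.

The rest adapts known tools: the spectral analysis of \cite{CMu,CM}, topological shooting as in \cite{CMM,Yu}, and invariant cones as in \cite{BJ,NS}. We run the cone argument in $H^{1/2}\times H^{-1/2}$ and never translate the difference of two solutions. This replaces the mobile distance of \cite{NS}.

\section{Preliminaries}

\subsection{Standard facts}
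Let $F(s)=\int_0^sf$ and
\[
e_0=\tfrac12(u_t^2+|\nabla u|^2+u^2),\qquad e=e_0-F(u),\qquad P=-u_t\nabla u,\qquad \lag=u_t^2-e .
\]
We use the subcritical Cauchy theory \cite{GV}. Equation \eqref{KG} is locally well-posed in $\HH$, and a solution continues as long as it is bounded in $\HH$. For $d\ge3$ and a bounded interval $J$, its norm in $L^{2(d+1)/(d-2)}(J\times\R^d)$ is bounded in terms of $|J|$ and $\sup_J\|\vec u\|$. The conservation laws
\begin{equation}\label{cons}
\partial_te+\operatorname{div}P=0,\qquad \partial_tP+\operatorname{div}(\nabla u\otimes\nabla u)+\nabla\lag=0
\end{equation}
hold in the sense of distributions.

Let $\WW=H^{1/2}\times H^{-1/2}$. On $[0,T]\times\R^d$ let $\VV=L^\infty+L^{(d+1)/2}$. The Strichartz estimate \cite{St}, H\"older's inequality and a subdivision of $[0,T]$ give
\begin{equation}\label{str}
\|\vec w\|_{L^\infty\WW}+\|w\|_{L^{\frac{2(d+1)}{d-1}}}\le C\Big(\|\vec w(0)\|_\WW+\|(\partial_t^2-\Delta+1-V)w\|_{L^1L^2+L^{\frac{2(d+1)}{d+3}}}\Big),
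\end{equation}
where $C$ depends on $T$ and on a bound for $\|V\|_\VV$. For $d=1$, take $\VV=L^\infty$ and omit the two spaces with fractional exponents. In particular, the equation
\begin{equation}\label{lin}
w_{tt}-\Delta w+w=Vw
\end{equation}
is well-posed in $\WW$, and its propagator is Lipschitz in $V$ on bounded subsets of $\VV$. The difference $w=\tilde u-u$ of two solutions of \eqref{KG} solves \eqref{lin} with $V=\int_0^1f'(u+sw)\,ds$.

Increase $p$ within the subcritical range so that $f'(s)=o(|s|^{p-1})$ at infinity and $(p-1)(d+1)\ge4$. Then for every $\eta>0$
\begin{equation}\label{N}
|f'(a)-f'(a')|\le\eta(1+|a|^{p-1})+C_\eta|a-a'|^{p-1}.
\end{equation}
For $d\ge3$ we have $(p-1)(d+1)/2<2(d+1)/(d-2)$. So \eqref{N} and interpolation, or the Gagliardo--Nirenberg inequality if $d\le2$, give the following.

\smallskip\noindent\textbf{(V)} \emph{On sets bounded in $L^\infty H^1$, and also in $L^{2(d+1)/(d-2)}$ if $d\ge3$, the map $u\mapsto f'(u)\in\VV$ is bounded and uniformly continuous for the $L^\infty L^2$ norm.}

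\subsection{One soliton}
Drop the index $j$ and take $y=0$. By elliptic regularity and Agmon estimates, the derivatives of $Q$ up to order three lie in an exponentially weighted $L^2$ space, and $Q$ is bounded and decays exponentially. Let $\rho_i$ be orthonormal eigenfunctions spanning the negative space of $\LL$, with $\LL\rho_i=-\nu_i^2\rho_i$ and $\nu_i>0$. The derivatives of $\rho_i$ up to order two decay, in the $L^2$ sense, at any exponential rate below $(1+\nu_i^2)^{1/2}$.

In the frame moving with the soliton, the linearized flow has generator
\[
\cA w=\big(w_2+v\cdot\nabla w_1,\ \Delta w_1-w_1+f'(q)w_1+v\cdot\nabla w_2\big).
\]
It preserves $\omega(w,w')=\int(w_2w_1'-w_1w_2')$ and the symmetric form $B(w,w')=\omega(w',\cA w)$. If $w_1=W(\xi)$, then
\[
B(w):=B(w,w)=\|w_2+v\cdot\nabla w_1\|_{L^2}^2+\gamma^{-1}\langle\LL W,W\rangle .
\]
So $B$ has the same Morse index as $\LL$. Its kernel is
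\[
\mathcal Z=\ker\cA=\{(w_1,-v\cdot\nabla w_1):w_1=Z(\xi),\ Z\in\ker\LL\}.
\]

Put $\lambda_i=\nu_i/\gamma$. Boosting the solutions $e^{\pm\nu_it}\rho_i$ gives the modes
\[
Y_i^\pm=\big(\phi_i^\pm,(\pm\lambda_i-v\cdot\nabla)\phi_i^\pm\big),\qquad \phi_i^\pm=(2\nu_i)^{-1/2}e^{\mp\nu_iv\cdot\Lambda x}\rho_i(\xi),
\]
with $\cA Y_i^\pm=\pm\lambda_iY_i^\pm$. They decay exponentially because $|v|<1$.

By the symmetry of $B$, two eigenvectors of $\cA$ are $\omega$-orthogonal unless their eigenvalues add up to zero. If $\nu_i=\nu_k$, direct computation shows that $\omega(Y_i^+,Y_k^-)-\delta_{ik}$ is a multiple of $\langle\rho_i,Ov\cdot\nabla\rho_k\rangle$. This vanishes because $[\LL,x]=-2\nabla$. Hence $\omega(Y_i^+,Y_k^-)=\delta_{ik}$ for all $i,k$. The functionals
\[
a_i^+(w)=\omega(w,Y_i^-),\qquad a_i^-(w)=-\omega(w,Y_i^+)
\]
are therefore dual to the $Y_i^\pm$, and they vanish on $\mathcal Z$. Let $\Pi$ be the $L^2$ projection onto $\{Z(\xi):Z\in\ker\LL\}$.

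\begin{lem}
Uniformly in $O$ and $t\ge0$,
\begin{gather}
B(w)\ge c\|w\|^2-C\big(|a^+(w)|^2+|a^-(w)|^2+\|\Pi w_1\|_{L^2}^2\big),\label{coer}\\
\|e^{t\cA}w\|_\WW\lesssim(1+t)\|w\|_\WW+|a^+(e^{t\cA}w)|.\label{grow}
\end{gather}
\end{lem}

\begin{proof}
The first bound is essentially the coercivity estimate of \cite{CM}. On each plane spanned by $Y_i^+,Y_i^-$ the form $B$ has signature $(1,1)$, and these planes are $B$-orthogonal. They exhaust the Morse index. So on their $B$-orthogonal complement $\HH^c=\{a^+=a^-=0\}$ we have $B\ge0$, with equality only on $\mathcal Z$. Since $B$ is a compact perturbation of a coercive form, it is coercive on $\HH^c\cap\{\Pi w_1=0\}$. This gives \eqref{coer}. Uniformity follows from compactness of $SO(d)$.

Let $w(t)=e^{t\cA}w$ with $w\in\HH^c$. Conservation of $B$ and \eqref{coer} give $\dist(w(t),\mathcal Z)\lesssim\|w\|$. Hence $\|\partial_tw_1\|_{L^2}=\|w_2+v\cdot\nabla w_1\|_{L^2}\lesssim\|w\|$, and so $\|w(t)\|\lesssim(1+|t|)\|w\|$ for $t\in\R$.

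The projection $\Pi^cw=w-\sum_{i,\pm}a_i^\pm(w)Y_i^\pm$ satisfies $\omega(e^{t\cA}\Pi^cw,w')=\omega(w,e^{-t\cA}\Pi^cw')$. By duality, $e^{t\cA}\Pi^c$ has norm $O(1+|t|)$ on $L^2\times H^{-1}$ as well. Interpolation gives the same bound on $\WW$, and \eqref{grow} follows.
\end{proof}

\subsection{Modulation}\label{s:mod}
Call $\theta$ \emph{separated} if $|y_j-y_k|\ge L/2$ for $j\neq k$; here $L$ is always large. Translate the modes of the $j$th soliton to $y_j$, and collect the functionals of all solitons into $a_\theta^\pm:\WW\to\R^K$. These are bounded and Lipschitz in $\theta$. Let $\lambda$ be the diagonal $K\times K$ matrix of growth rates, and $\lambda_0>0$ a lower bound for its entries.

At $\theta=\theta^0$, put $\HH^{cs}=\HH\cap\ker a^+_{\theta^0}$. Let $Y_b$ be the unique combination of the modes $Y^+$ with $a_{\theta^0}^+(Y_b)=b$. It exists, and $\|Y_b\|\lesssim|b|$, because the overlaps between different solitons are $O(e^{-cL})$.

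Choose a complement $\mathfrak m_j$ of $\{\Omega:\Omega x\cdot\nabla Q_j=0\}$ in $\mathfrak{so}(d)$. Then $(\Omega,a)\mapsto(\Omega x+a)\cdot\nabla Q_j$ is an isomorphism from $\mathfrak m_j\times\R^d$ onto $\ker\LL_j$. (For injectivity, pair with $xQ_j$ to get $a=0$.) For $\zeta=(\Omega_j,a_j)_j\in\prod_j(\mathfrak m_j\times\R^d)$ write $\theta+\zeta=(e^{\Omega_j}O_j,y_j+a_j)_j$.

The map $\zeta\mapsto S(\theta+\zeta)\in\HH$ is $C^2$ near $0$, with uniform bounds. Its derivative $DS(\theta)$ maps the $j$th factor isomorphically onto the space $\mathcal Z$ of the $j$th soliton. So for separated $\theta$ and small $\zeta$,
\begin{equation}\label{tan}
\|S(\theta+\zeta)-S(\theta)\|_\WW\simeq|\zeta|,\qquad |a_\theta^\pm(S(\theta+\zeta)-S(\theta))|\lesssim|\zeta|^2+e^{-cL}|\zeta| .
\end{equation}

\begin{lem}\label{geo}
If $\theta$ is separated, $\theta'$ is arbitrary and $\|S(\theta')-S(\theta)\|_\WW$ is small enough, then $S(\theta')=S(\theta+\zeta)$ for some $\zeta$ with $|\zeta|\lesssim\|S(\theta')-S(\theta)\|_\WW$.
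\end{lem}

\begin{proof}
Consider a sequence with $L\to\infty$ and $\|S(\theta')-S(\theta)\|_\WW\to0$. Pass to a subsequence along which the rotations converge, and each $y_k'-y_j$ converges or tends to infinity. After translation by $y_j$, the sequence $S(\theta)$ has a nonzero weak limit. So $y_k'-y_j$ converges for some $k$. There are $N$ centers of each kind, so this $k$ is unique, and the two limiting solitons coincide.

The relation $w_2=-v\cdot\nabla w_1$ determines $v$, so $k=j$. The normalization $\int xQ_j^2=0$ gives $y_j'-y_j\to0$. Hence $O_j'O_j^{-1}$ approaches the stabilizer of $Q_j$. It is therefore an element of the stabilizer times $e^{\Omega_j}$, with $\Omega_j\in\mathfrak m_j$ tending to $0$. Now apply \eqref{tan}.
\end{proof}

Let $\theta^0\in\Theta(L)$ and let $\varrho=\|\vec u(0)-S(\theta^0)\|$ be small. We write
\begin{equation}\label{dec}
\vec u(t)=S(\theta(t))+\eps(t),\qquad \langle\eps_1,Z(\xi_j)\rangle=0\quad\text{for all $j$ and }Z\in\ker\LL_j .
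\end{equation}
At $t=0$ the implicit function theorem gives $\theta(0)=\theta^0+\zeta$ with $|\zeta|+\|\eps(0)\|\lesssim\varrho$.

For $t>0$ we set $\dot O_j=\Omega_jO_j$ and $\dot y_j=v_j+a_j$, and determine $\zeta(t)=(\Omega_j,a_j)_j$, with $\Omega_j\in\mathfrak m_j$, by differentiating the orthogonality conditions. We have
\begin{equation}\label{eqeps}
\partial_t\eps=\Big(\eps_2,\ \Delta\eps_1-\eps_1+f(u)-\sum_jf(q_j)\Big)-DS(\theta)\zeta(t).
\end{equation}
So $\zeta(t)$ solves a uniformly invertible linear system with right side $O(\|\eps\|)$. The coefficients are Lipschitz in $\theta$ and continuous in $\vec u$. The resulting ODE defines a $C^1$ path $\theta(t)$, depending continuously on the data, as long as $\theta(t)$ is separated and $\|\eps(t)\|\le\delta_1$. Here $\delta_1$ is a small constant. During this time
\begin{equation}\label{par}
|\dot y_j-v_j|+|\dot O_j|\lesssim\|\eps\|,\qquad |y_j(t)-y_j^0-tv_j|\lesssim\delta_1(1+t).
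\end{equation}
By \eqref{sep}, for $\delta_1$ small, $\theta(t)\in\Theta(L-1)$. So separation is never lost. Moreover,
\begin{equation}\label{dist}
\|\eps(t)\|\lesssim\dist(\vec u(t),\cS).
\end{equation}
Indeed, suppose that $\eps'=\vec u-S(\theta')$ has $\|\eps'\|\le\|\eps\|$. By Lemma~\ref{geo}, $\eps-\eps'=S(\theta+\zeta)-S(\theta)$ with $\zeta$ small. The orthogonality conditions give $|\zeta|\lesssim\|\eps'\|+|\zeta|^2$, so $\|\eps\|\lesssim\|\eps'\|$.

In estimates involving $\eps$, the symbol $o(1)$ denotes a quantity that tends to $0$ as $L\to\infty$ and the bound on $\|\eps\|$ tends to $0$. Put $a^\pm(t)=a^\pm_{\theta(t)}(\eps(t))$. Then
\begin{equation}\label{ode}
|\dot a^\pm\mp\lambda a^\pm|\le o(1)\|\eps\|+Ce^{-cL}.
\end{equation}
To see this, let $Y$ be a mode of the $j$th soliton. By \eqref{eqeps} and \eqref{par},
\[
\tfrac d{dt}\omega(\eps,Y)=-\omega(\eps,\cA_jY)+\Big\langle f(u)-\sum_kf(q_k)-f'(q_j)\eps_1,Y_1\Big\rangle-\omega(DS(\theta)\zeta,Y)+O(\|\eps\|^2).
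\]
The second term is handled by \eqref{N} and exponential decay, and the third by \eqref{tan}.

\section{Almost monotonicity of the momentum in a half-space}\label{s:mono}

If $\|\vec u\|\lesssim1$, Sobolev's inequality on a unit cube $D$ gives
\begin{equation}\label{cube}
\int_D\big(|F(u)|+|uf(u)|\big)\lesssim\Big(\int_De_0\Big)^{1+\alpha/2}.
\end{equation}
Fix a constant $C_*$. Call $\vec u\in\HH$ \emph{admissible} if $\|\vec u\|\le C_*$ and $\R^d$ can be partitioned into cells $D$ such that each cell is a union of unit lattice cubes, has diameter at most $C_*$, and satisfies
\[
\int_De_0\le C_*\int_De .
\]

The states \eqref{dec} are admissible, with a fixed $C_*$, when $\delta_1$ is small and $L$ is large. Indeed, by Pohozaev's identity the energy of $S_j$ equals $\|v_j\cdot\nabla q_j\|_{L^2}^2+M_j/\gamma_j$, where $M_j=\|\nabla Q_j\|_{L^2}^2/d>0$. So the cubes meeting a large fixed ball about $y_j$ can be taken as one cell. Each remaining cube is a cell by \eqref{cube}.

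If $\vec u$ is admissible and $w\ge0$ is bounded and $1$-Lipschitz, then
\begin{equation}\label{pos}
\int we\ge C_*^{-1}\int we_0-C\int_{\dist(x,\supp w)\le C_*}e_0 .
\end{equation}
This holds because on each cell $w$ oscillates by at most $C_*$ and $\int_D|e|\lesssim\int_De_0$.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$. Let $\sigma=\alpha/(16+2\alpha)$.

\begin{prop}\label{mono}
Let $u$ be a solution that is admissible at each $t\in[t_1,t_2]$. Let $|n|=1$, $|\beta|\le1$, $x_0\in\R^d$ and $0<\eta\le1$. Put $z=n\cdot(x-x_0)-\beta t$ and
\[
I(t)=\int\chi(z/R)\,(n\cdot P-\beta e)\,dx .
\]
Suppose that $\int_{|z|\le2R+\eta(t-t_1)}e_0\,dx\le\cE$ for $t\in[t_1,t_2]$. Then for $R\ge R_0$,
\[
I(t_2)\ge I(t_1)-C\cE R^{-\sigma}.
\]
The constants $C,R_0$ depend only on $d,f,C_*,\eta$, and not on $t_2-t_1$.
\end{prop}

We may assume $0<\cE\le C_*^2$. By the first law in \eqref{cons}, there is a $C^1$ function $\Psi(t,s)$ on $[t_1,t_2]\times\R$ with
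\[
\Psi_t=\int_{z>s}(n\cdot P-\beta e)\,dx,\qquad \Psi_s=-\int_{z>s}e\,dx .
\]
The key fact is that $\Psi$ is convex in $t$ up to a sublinear error.

\begin{lem}\label{conv}
Let $J=[t',t'']\subset[t_1,t_2]$ have sufficiently large length $h$. Suppose that $\int_{|z-s_0|\le\eta h/3}e_0\le\cE$ on $J$. Then on $J$ the function $\Psi(\cdot,s_0)$ exceeds its chord by at most $C\cE h^{1-2\sigma}$.
\end{lem}

\begin{proof}
Shift $s$ so that $s_0=0$. Test the energy law against a function of $z$ that goes from $0$ to $1$ across $|z|\le\eta h/4$, with slope $O(1/h)$. This shows that $\Psi_s$ oscillates by $O(\cE)$ on $J\times\{|s|\le\eta h/4\}$. After adding a constant multiple of $s$ to $\Psi$, we may assume $|\Psi_s|\lesssim\cE$ there.

\emph{Step 1: smoothing and correcting $\Psi$.}
Let $\ell=h^{1/2-\sigma}$, so that $\ell^{4+\alpha/2}=h^2$ and $\ell^2\ll h$. Let $k\ge0$ be a standard even mollifier supported in $[-\ell,\ell]$. For a density $G$ write $[G](t,s)=\int k(z-s)G\,dx$. Define
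\[
\Phi=\Psi*_sk-\tfrac14(1-\beta^2)[u^2]\qquad\text{on } \mathcal R=J\times[-2\ell^2,2\ell^2].
\]
On $\mathcal R$ we have $|\Phi-\Psi|\lesssim\cE\ell$ and $|\Phi_s|\le C_1\cE$. Write $u_n=n\cdot\nabla u$. The conservation laws give
\[
\partial_t^2(\Psi*k)=\big[u_n^2+\lag-2\beta\,n\cdot P+\beta^2e\big]=\big[(u_n+\beta u_t)^2\big]+(1-\beta^2)[\lag].
\]
The equation gives
\[
\partial_t^2[u^2]=4[\lag]+[2uf(u)-4F(u)]+O\Big(\ell^{-2}\int_{|z-s|\le\ell}e_0\Big),
\]
where the error collects the terms in which a derivative falls on $k$. So $\Phi$ is $C^2$ in $t$, and the terms $[\lag]$ cancel in $\Phi_{tt}$. Put $E(t,s)=\int_{|z-s|\le2\ell}e_0$. Summing \eqref{cube} over the cubes that meet $\{|z-s|\le\ell\}$, we get
\begin{equation}\label{Phitt}
\Phi_{tt}\ge-C\ell^{-1}E^{1+\alpha/2}-C\ell^{-2}E .
\end{equation}

\emph{Step 2: the field is small at a touching point.}
Let $c(t)$ be the chord of $\Phi(\cdot,0)$ over $J$. With $C_2$ to be chosen, let $(t_*,s_*)$ be a maximum point on $\mathcal R$ of
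\[
W(t,s)=\Phi(t,s)-c(t)-2C_1\cE\ell^{-2}s^2-C_2\cE\ell^{-2-\alpha/2}(t-t')(t''-t).
\]
For $|s|\ge\ell^2$ we have $W(t,s)<W(t,0)$. So $|s_*|<\ell^2$. Comparing with the points $s_*\pm4\ell$ gives
\[
\Phi(t_*,s_*+4\ell)+\Phi(t_*,s_*-4\ell)-2\Phi(t_*,s_*)\le64C_1\cE .
\]
The left side equals $\int w(z-s_*)e\,dx+O(\cE/\ell)$, where $w=(4\ell-|\cdot|)_+*k$. This weight is nonnegative, $1$-Lipschitz, supported in $[-5\ell,5\ell]$, and at least $\ell$ on $[-2\ell,2\ell]$. Therefore \eqref{pos} yields
\[
E(t_*,s_*)\lesssim\cE/\ell .
\]

\emph{Step 3: conclusion.}
By \eqref{Phitt}, $\Phi_{tt}(t_*,s_*)\ge-C_3\cE\ell^{-2-\alpha/2}$, where $C_3>0$ does not depend on $C_2$. Take $C_2=C_3$. Then $W_{tt}(t_*,s_*)>0$, so $t_*$ is an endpoint of $J$. Hence $\max W\le C_1\cE\ell^2$. Evaluating $W$ at $s=0$ gives
\[
\Phi(t,0)-c(t)\lesssim\cE\big(\ell^2+\ell^{-2-\alpha/2}h^2\big)=2\cE h^{1-2\sigma}.
\]
Since $|\Phi-\Psi|\lesssim\cE\ell$, the lemma follows.
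\end{proof}

\begin{proof}[Proof of Proposition~\ref{mono}]
By \eqref{cons} and \eqref{cube}, $|I'|\lesssim\cE/R$. This settles the case $t_2-t_1\le2\sqrt R$. Otherwise divide $[t_1,t_2]$ into consecutive intervals of lengths
\[
h,\ 2h,\ \dots,\ 2^mh,\ 2^mh,\ \dots,\ 2h,\ h,\qquad\text{with } m\ge0,\ \sqrt R\le h\le3\sqrt R .
\]
The union $[t',t'']$ of two adjacent intervals has length at most $3(h+t'-t_1)$. So Lemma~\ref{conv} applies to it for every $|s_0|\le R$.

Now $I$ is the time derivative of the average $\int R^{-1}\chi'(s/R)\Psi(t,s)\,ds$. Hence the mean of $I$ over an interval of length $2^ih$ exceeds its mean over the next interval by at most $C\cE(2^ih)^{-2\sigma}$. These errors sum to $O(\cE R^{-\sigma})$. Finally, the means over the first and last intervals differ from $I(t_1)$ and $I(t_2)$ by $O(\cE R^{-1/2})$.
\end{proof}

\section{A Crofton formula}\label{s:cro}

Let $dn$ be the uniform probability measure on $S^{d-1}$. On $S^{d-1}\times(0,1)$ define
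\[
d\mu=2d\,(1-\beta^2)^{-(d+2)/2}\,d\beta\,dn .
\]

\begin{lem}
For $|v|\le1$,
\begin{equation}\label{cro}
\int(n\cdot v-\beta)_+\,d\mu=1-\sqrt{1-|v|^2}.
\end{equation}
For $|v|<1$ and $\gamma=(1-|v|^2)^{-1/2}$,
\begin{equation}\label{cro2}
(\gamma,\gamma v)=(1,0)+\int\mathbf 1_{n\cdot v>\beta}\,(\beta,n)\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
Let $G$ be a positive definite matrix. Writing $\int x\otimes x\,e^{-x\cdot Gx}dx$ in polar coordinates gives
\[
d\int n\otimes n\,(n\cdot Gn)^{-(d+2)/2}dn=(\det G)^{-1/2}G^{-1}.
\]
For $|v|<1$, the Hessian of the left side of \eqref{cro} is this integral with $G=\mathrm{Id}-v\otimes v$. So it equals $\gamma\,\mathrm{Id}+\gamma^3v\otimes v$, which is the Hessian of the right side. Both sides and their gradients vanish at $v=0$. This proves \eqref{cro} for $|v|<1$, and monotone convergence gives the case $|v|=1$.

The gradient of \eqref{cro} is the spatial part of \eqref{cro2}. Taking its scalar product with $v$ and subtracting \eqref{cro} gives the first component.
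\end{proof}

Put $U_j=(\gamma_j,\gamma_jv_j)$. Fix $\beta_*\in(\max_j|v_j|,1)$ and let $\Sigma=S^{d-1}\times(0,\beta_*)$. Then $\mu(\Sigma)<\infty$. By \eqref{cro}, there is $c_0>0$ such that $\int_\Sigma(n\cdot v-\beta)_+d\mu=1-2c_0$ for all unit vectors $v$.

Let $\vartheta$ be any measurable function with $0\le\vartheta\le1+c_0$. Then the vector $(X^0,X')=(1,0)+\int_\Sigma\vartheta\cdot(\beta,n)\,d\mu$ is uniformly timelike:
\begin{equation}\label{time}
X^0-|X'|=\min_{|v|=1}\Big(1-\int_\Sigma\vartheta\cdot(n\cdot v-\beta)\,d\mu\Big)\ge1-(1+c_0)(1-2c_0)\ge c_0 .
\end{equation}

The next lemma lets us discard any small set of half-spaces.

\begin{lem}\label{disc}
There is $\mu_0>0$ with the following property. If $\mathcal B\subset\Sigma$ and $\mu(\mathcal B)\le\mu_0$, then there is a measurable $h:\Sigma\to[0,1+c_0]$, vanishing on $\mathcal B$, such that
\[
U_j=(1,0)+\int_\Sigma\mathbf 1_{n\cdot v_j>\beta}\,(\beta,n)\,h\,d\mu\qquad\text{for all }j .
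\]
\end{lem}

\begin{proof}
Let $Z=(\mathbf 1_{n\cdot v_j>\beta}(\beta,n))_j$, a bounded function with values in $\R^{N(d+1)}$. Almost everywhere, $Z$ lies in the range $V$ of the matrix $\int_\Sigma Z\otimes Z\,d\mu$. For small $\mu_0$, the matrix $G=\int_{\Sigma\setminus\mathcal B}Z\otimes Z\,d\mu$ is uniformly invertible on $V$. Put $a=G^{-1}\int_{\mathcal B}Z\,d\mu=O(\mu_0)$ and $h=(1+a\cdot Z)\mathbf 1_{\Sigma\setminus\mathcal B}$. Then $\int_\Sigma Zh\,d\mu=\int_\Sigma Z\,d\mu$, and \eqref{cro2} applies.
\end{proof}

\section{Stability and existence of trapped solutions}

For a bounded vector field $X=(X^0,X')$ on $\R^d$, put
\[
H_X(\vec u)=\int(X^0e-X'\cdot P)\,dx .
\]

\begin{lem}\label{HX}
Let $\vec u$ be as in \eqref{dec}. Suppose that, for fixed constants $c',C'>0$, we have $|X|\le C'$ and $X^0-|X'|\ge c'$ everywhere, and $X=U_j$ on $\{|x-y_j|\le c'L\}$. Then, for $\delta_1$ small and $L$ large,
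\[
c\|\eps\|^2-C\big(|a^+|^2+|a^-|^2+e^{-cL}\big)\le H_X(\vec u)-\sum_jM_j\le C\big(\|\eps\|^2+e^{-cL}\big).
\]
\end{lem}

\begin{proof}
The soliton $S_j$ is a critical point of $H_{U_j}$, with value $M_j$ and Hessian $\gamma_jB_j$. By \eqref{N} and exponential decay,
\[
H_X(\vec u)=\sum_jM_j+\tfrac12B_X(\eps)+o(1)\|\eps\|^2+O(e^{-cL}),
\]
where
\[
B_X(\eps)=\int X^0\Big(\eps_2^2+|\nabla\eps_1|^2+\eps_1^2-\sum_jf'(q_j)\eps_1^2\Big)+2\eps_2\,X'\cdot\nabla\eps_1 .
\]
This gives the upper bound.

For the lower bound, take cutoffs with $\sum_{j=0}^N\varphi_j^2=1$ and $|\nabla\varphi_j|\lesssim1/L$. For $j\ge1$, let $\varphi_j$ be supported in $\{|x-y_j|\le c'L\}$ and equal to $1$ on the ball of half that radius. Expanding pointwise,
\[
B_X(\eps)=\sum_{j\ge1}\gamma_jB_j(\varphi_j\eps)+B_X(\varphi_0\eps)+o(1)\|\eps\|^2 .
\]
The potential is $o(1)$ on $\supp\varphi_0$, so $B_X(\varphi_0\eps)\ge\frac12c'\|\varphi_0\eps\|^2$. Apply \eqref{coer} to each $\varphi_j\eps$. The cutoff changes the linear functionals in \eqref{coer} by $o(1)\|\eps\|$, so the orthogonality in \eqref{dec} finishes the proof.
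\end{proof}

\begin{prop}\label{apr}
Let $\delta_1$ be small and $L$ large. Suppose that \eqref{dec} holds on $[0,T]$ with $m:=\sup_{[0,T]}\|\eps\|\le\delta_1$. Then, uniformly in $T$,
\[
m\lesssim\varrho+e^{-cL}+\sup_{[0,T]}|a^+| .
\]
\end{prop}

\begin{proof}
By \eqref{ode}, $|a^-|\lesssim\varrho+e^{-cL}+o(1)m$. Write $\Xi$ for a quantity of the form
\[
\varrho^2+e^{-cL}+\sup_{[0,T]}|a^+|^2+o(1)m^2 .
\]
We will divide $[0,T]$ into $O(N^2)$ intervals $[t_1,t_2]$, and prove on each of them that
\begin{equation}\label{gron}
\|\eps(t)\|^2\lesssim\|\eps(t_1)\|^2+\Xi+\int_{t_1}^tk(s)\|\eps(s)\|^2ds,\qquad k\ge0,\quad\int_{t_1}^{t_2}k\lesssim1 .
\end{equation}
Gronwall's lemma and induction then give $m^2\lesssim\Xi$. Absorbing $o(1)m^2$ proves the proposition.

Let $\bar y_j(t)=y_j^0+tv_j$ and $d_{jk}=|y_j^0-y_k^0|$. Let $A\ge10$ be a large constant, chosen below in terms of $d$, $N$ and the velocities only. We then choose $\delta_1$ and $1/L$ small. By \eqref{par}, $|y_j(t)-\bar y_j(t)|$ is then as small a multiple of $L+t$ as we wish.

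Call a time \emph{critical} if it belongs to
\[
[0,L]\cup\bigcup_{j<k}[d_{jk}/A,\,Ad_{jk}].
\]
This divides $[0,T]$ into critical and noncritical intervals. Fix a smooth $\varphi:\R^d\to[0,1]$ with $\varphi=1$ on $|x|\le2$ and $\varphi=0$ on $|x|\ge3$.

\smallskip\emph{Critical intervals.} Take
\[
X=(1,0)+\sum_j\varphi\Big(\frac{8(x-\bar y_j(t))}{L+\kappa t}\Big)\big(U_j-(1,0)\big).
\]
By \eqref{sep} the cutoffs have disjoint supports, so Lemma~\ref{HX} applies. The derivatives $\partial_{t,x}X$ are $O((L+t)^{-1})$, and they are supported at distance $\gtrsim L$ from all solitons. By \eqref{cons},
\[
\big|\tfrac d{dt}H_X\big|\lesssim(L+t)^{-1}\big(\|\eps\|^2+e^{-cL}\big).
\]
The integral of $(L+t)^{-1}$ over all critical times is at most $1+N^2\log A$. This gives \eqref{gron}.

\smallskip\emph{Noncritical intervals.} Here $t_1\ge L$, and for each pair either $d_{jk}\le t_1/A$ or $d_{jk}\ge At_2$. The first alternative is an equivalence relation; call its classes \emph{clusters}. For each cluster $a$, let $x_a$ be one of the points $y_j^0$ with $j\in a$. Let $\mathcal B_a$ be the set of $(n,\beta)\in\Sigma$ such that
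\[
|n\cdot v_j-\beta|\le4/A\ \text{ for some }j,\qquad\text{or}\qquad|n\cdot(x_b-x_a)|\le5t_2\ \text{ for some cluster }b\ne a .
\]
Since $|x_b-x_a|\ge At_2$, we have $\mu(\mathcal B_a)\lesssim1/A$. Fix $A$ so that $\mu(\mathcal B_a)\le\mu_0$, and let $h_a$ be given by Lemma~\ref{disc}. With $R=t_1/A$ and $z_a=n\cdot(x-x_a)-\beta t$, define
\[
X_a(t,x)=(1,0)+\int_\Sigma\chi(z_a/R)\,(\beta,n)\,h_a\,d\mu .
\]
By \eqref{time}, $X_a$ is uniformly timelike. For $(n,\beta)\notin\mathcal B_a$ and $t\in[t_1,t_2]$, the definitions give two facts.
\begin{enumerate}
\item[(i)] At each point $\bar y_j(t)$ we have $|z_a|\ge3t/A$. If $j\in a$, the sign of $z_a$ there is that of $n\cdot v_j-\beta$.
\item[(ii)] For $b\ne a$, on the ball $|x-x_b|\le3t_2$ we have $|z_a|\ge t_2\ge R$. The sign of $z_a$ there is that of $n\cdot(x_b-x_a)$.
\end{enumerate}
By (i) and Lemma~\ref{disc}, $X_a=U_j$ on $|x-\bar y_j(t)|\le t/A$ for $j\in a$. By (ii), for $b\ne a$, the field $X_a$ equals a constant vector $X_{ab}$ on the support of $\varphi_b=\varphi((x-x_b)/t_2)$.

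Also by (i), the region $|z_a|\le2R+(t-t_1)/A$ is at distance $\gtrsim L$ from all solitons. So Proposition~\ref{mono} applies with $\eta=1/A$ and $\cE=C(m^2+e^{-cL})$. Let $I_{n,\beta}$ be the corresponding half-space momentum. Then
\[
H_{X_a}=\int e\,dx-\int_\Sigma I_{n,\beta}\,h_a\,d\mu .
\]
The energy is conserved and $h_a\ge0$. Therefore
\begin{equation}\label{Ha}
H_{X_a}(t)\le H_{X_a}(t_1)+CL^{-\sigma}(m^2+e^{-cL})\qquad(t_1\le t\le t_2).
\end{equation}

Finally, set
\[
X=\sum_a\Big(1-\sum_{b\ne a}\varphi_b\Big)X_a=\sum_aX_a-\sum_{a\ne b}\varphi_bX_{ab}.
\]
The $\varphi_b$ have disjoint supports. So the coefficients of the $X_a$ are nonnegative and add up to at least $1$. On $|x-\bar y_j(t)|\le t/A$, with $j\in a$, we have $\varphi_a=1$ and hence $X=X_a=U_j$. Thus Lemma~\ref{HX} applies to $X$.

The gradients $\nabla\varphi_b$ are $O(1/t_2)$, and they are supported at distance $\gtrsim L$ from all solitons. Hence $|\frac d{dt}H_{\varphi_bX_{ab}}|\lesssim t_2^{-1}(\|\eps\|^2+e^{-cL})$. Together with \eqref{Ha}, this gives \eqref{gron} with $k=1/t_2$.
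\end{proof}

We choose the constants of Theorem~\ref{main} in the following order: $\delta\ll\delta_1$, then $r\ll\delta$, then $L_0$ large, with $e^{-cL_0}\ll r$. For data $S(\theta^0)+\psi+Y_b$ we have $\varrho\lesssim\|\psi\|+|b|$, and \eqref{tan} gives
\begin{equation}\label{a0}
a^+(0)=b+O(\varrho^2+e^{-cL}\varrho).
\end{equation}

\subsection*{Trapped solutions satisfy the estimate in (b)}
Let $\|\psi\|<r$ and $|b|\le2r$, and suppose that the solution is $\delta$-trapped. By \eqref{dist} and continuity, the decomposition \eqref{dec} is global and $m=\sup_{t\ge0}\|\eps\|\lesssim\delta$. Since $a^+$ is bounded, we can integrate \eqref{ode} backward from infinity:
\[
|a^+(t)|\le o(1)m+Ce^{-cL}.
\]
Proposition~\ref{apr} then gives $m\lesssim\varrho+e^{-cL}$. By \eqref{a0}, $|b|\le o(1)\|\psi\|+Ce^{-cL}<r$. With \eqref{par}, this proves the estimate in (b).

\subsection*{For each $\psi$ some $b$ is trapped}
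Fix $\|\psi\|<r$, and suppose that no $b$ with $|b|\le2r$ gives a trapped solution. As long as $|a^+|\le r$, Proposition~\ref{apr} gives $\|\eps\|\lesssim r\ll\delta$. So the solution and its decomposition continue, and there is a first time $\tau(b)\in[0,\infty)$ at which $|a^+|\ge r$. At that time, \eqref{ode} gives
\[
\tfrac d{dt}|a^+|\ge\lambda_0r-o(1)r-Ce^{-cL}>0 .
\]
Hence $\tau$ is continuous, and $b\mapsto a^+(\tau(b))$ is a continuous map from $\{|b|\le2r\}$ to $\R^K\setminus\{0\}$. On $|b|=2r$, \eqref{a0} shows that $\tau(b)=0$ and $|a^+(0)-b|<r$. So the map has degree one and must vanish somewhere. This is a contradiction.

\section{Uniqueness and $C^1$ regularity}

For $\theta=(O_j,y_j)_j$ let $\theta^t=(O_j,y_j+tv_j)_j$ and $V_j(t,x)=f'(q_j(x-tv_j))$.

\begin{lem}\label{step}
There is $C_0\ge1$ with the following property. Let $T,M\ge1$. Suppose that $\theta$ is separated, and that $1/L$ and $\|V-\sum_jV_j\|_\VV$ are small enough in terms of $T,M$. Then every solution of \eqref{lin} on $[0,T]$ satisfies
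\begin{align*}
|a^+_{\theta^T}(\vec w(T))|&\ge e^{\lambda_0T}|a_\theta^+(\vec w(0))|-\|\vec w(0)\|_\WW/M,\\
\|\vec w(T)\|_\WW&\le C_0T\|\vec w(0)\|_\WW+C_0|a^+_{\theta^T}(\vec w(T))| .
\end{align*}
The same holds if $\theta^T$ is replaced by any parameter sufficiently close to it, in terms of $T,M$.
\end{lem}

\begin{proof}
Take a partition of unity $\sum_{j=1}^N\chi_j=1$, bounded in $C^1$, with $\chi_j=\delta_{jk}$ on $|x-y_k|\le L/8$. Multiplication by $\chi_j$ is uniformly bounded on $\WW$. Let $w_j$ solve \eqref{lin} with potential $V_j$ and data $\chi_j\vec w(0)$.

By finite speed of propagation, $w_j$ vanishes on $|x-y_k|<L/8-T$ for $k\ne j$. Outside these balls, $V-V_j$ is small in $\VV$. So by \eqref{str}, the norm $\|\vec w-\sum_j\vec w_j\|_{L^\infty\WW}$ is an arbitrarily small multiple of $\|\vec w(0)\|_\WW$. The same is true of the functionals $a^+$ of the $k$th soliton applied to $\vec w_j$, for $k\ne j$.

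The functionals $a^+$ of the $j$th soliton applied to $\vec w_j$ evolve exactly by their exponential factors. This gives the first inequality. The second follows from \eqref{grow} applied to each $w_j$. The last assertion holds because $a_\theta^+$ is Lipschitz in $\theta$ and $\|\vec w(T)\|_\WW\le C(T)\|\vec w(0)\|_\WW$.
\end{proof}

Fix $T\ge1$ with $\Gamma:=e^{\lambda_0T}-1\ge4C_0T$, and let $M\ge2C_0$. Let $u,\tilde u$ be two trapped solutions as in the previous section, whose remainders $\eps,\tilde\eps$ are bounded by $\delta'$ for all $t\ge0$. Let $\theta(t)$ be the parameters of $u$. Put $w=\tilde u-u$ and
\[
x_n=\|\vec w(nT)\|_\WW,\qquad a_n=|a^+_{\theta(nT)}(\vec w(nT))|,\qquad n=0,1,2,\dots
\]
By \eqref{str} and (V), $\|\vec w(t)\|_\WW\le C_Tx_n$ on $[nT,(n+1)T]$. Suppose that $\eta$, $\delta'$ and $1/L$ are small in terms of $M$. By (V) and \eqref{par}, Lemma~\ref{step} applies on this interval whenever $x_n\le\eta$. It gives
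\begin{equation}\label{rec}
a_{n+1}\ge e^{\lambda_0T}a_n-x_n/M,\qquad x_{n+1}\le C_0Tx_n+C_0a_{n+1}.
\end{equation}
These inequalities imply invariance of a cone:
\begin{equation}\label{cone}
x_n\le Ma_n\quad\Longrightarrow\quad a_{n+1}\ge\Gamma a_n\ \text{ and }\ x_{n+1}\le Ma_{n+1}.
\end{equation}

\begin{lem}\label{out}
Given $M\ge2C_0$, choose $\eta$ small, and then $\delta'$ and $1/L$ small. Then $x_n\le\eta$ implies $a_n\le x_n/M$.
\end{lem}

\begin{proof}
Suppose not. By \eqref{cone}, $a_n$ grows geometrically as long as $x_n\le\eta$. Since $a_n\lesssim x_n$, at some later index we have $\eta<x_n\le C_T\eta$ and $x_n\le Ma_n$.

At that time $\vec w=S(\tilde\theta)-S(\theta)+O(\delta')$. So Lemma~\ref{geo} and \eqref{tan} give $a_n\lesssim x_n^2+\delta'+e^{-cL}$. Hence
\[
\eta\le CM\big(C_T^2\eta^2+\delta'+e^{-cL}\big),
\]
which is false for the stated choice of constants.
\end{proof}

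\subsection*{Uniqueness and the Lipschitz bound}
Let the data of $u,\tilde u$ have coordinates $(\psi,b)$ and $(\tilde\psi,\tilde b)$. If $x_0\le\eta$, Lemma~\ref{out} at $n=0$ gives
\begin{equation}\label{lip}
|\tilde b-b|\le C\big(M^{-1}+|\theta(0)-\theta^0|\big)\big(\|\tilde\psi-\psi\|+|\tilde b-b|\big).
\end{equation}
Fix a large $M$. Take $\delta$, $r$ and $1/L_0$ so small that \eqref{lip} applies to all trapped solutions with $\|\psi\|<r$ and $|b|\le2r$. Then the trapped value $b=g(\psi)$ is unique, and $g$ is Lipschitz. A solution that stays in the $\delta$-neighborhood of $\cS$ is bounded, hence global. This completes (a) and (b).

By (b), as $\|\psi\|+1/L\to0$ we may use \eqref{lip} near $\psi$ with arbitrarily large $M$. This gives (c), once we know that $g$ is differentiable.

\subsection*{The map $g$ is $C^1$}
Keep the fixed $M$. Fix $\psi$, with trapped solution $u$. Let $\mathcal U_n$ be the propagator of \eqref{lin} with $V=f'(u)$ from time $0$ to time $nT$, and put $l_n=a^+_{\theta(nT)}\circ\mathcal U_n$.

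For this linear equation, \eqref{rec} and \eqref{cone} hold at every step. Since $M$ is large, the vectors $Y_b$ lie in the cone at $n=0$. Hence
\begin{equation}\label{exp}
|l_n(Y_b)|\gtrsim\Gamma^n|b| .
\end{equation}
So the relation $l_n(\phi+Y_{G_n\phi})=0$ defines a bounded linear map $G_n:\HH^{cs}\to\R^K$.

Fix $n$. Let $u',u''$ be the trapped solutions for $\psi',\psi''$ in a small neighborhood of $\psi$, which may depend on $n$. Put $w=u''-u'$. For this pair, $x_i\le\eta$ for all $i\le n$. Lemma~\ref{out} and \eqref{rec} give $x_{i+1}\le2C_0Tx_i$ for $i<n$. Therefore
\[
\|\vec w(nT)\|_\WW\lesssim(\Gamma/2)^n\|\psi''-\psi'\| .
\]
As $\psi',\psi''\to\psi$, the potential in the equation for $w$ tends to $f'(u)$ in $\VV$ on $[0,nT]$, by (V). After shrinking the neighborhood, we thus have $\|\vec w(nT)-\mathcal U_n\vec w(0)\|_\WW\le\|\psi''-\psi'\|$. It follows that $|l_n(\vec w(0))|\lesssim(\Gamma/2)^n\|\psi''-\psi'\|$.

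On the other hand, $l_n(\vec w(0))=l_n(Y_b)$ with $b=g(\psi'')-g(\psi')-G_n(\psi''-\psi')$. By \eqref{exp},
\begin{equation}\label{strict}
|g(\psi'')-g(\psi')-G_n(\psi''-\psi')|\le C2^{-n}\|\psi''-\psi'\|
\end{equation}
in that neighborhood, with $C$ independent of $n$. Hence $(G_n)$ is Cauchy in operator norm, and its limit is the Fr\'echet derivative $Dg(\psi)$. This holds at every $\psi$. Moreover, \eqref{strict} gives $\|Dg(\psi')-G_n\|\le C2^{-n}$ for $\psi'$ near $\psi$. So $Dg$ is continuous.

\section{Asymptotic velocities and invariance}

\begin{proof}[Proof of Theorem~\ref{main}(d)]
Fix a unit vector $n$. Let $I_{R,\beta}$ be the quantity of Proposition~\ref{mono} with $x_0=0$. It is bounded in time. The proposition applies with $\cE=C_*^2$, so
\begin{equation}\label{osc}
\limsup_{t\to\infty}I_{R,\beta}-\liminf_{t\to\infty}I_{R,\beta}\lesssim R^{-\sigma}.
\end{equation}
Let $\chi_R(z)=\int_{-\infty}^z\chi(s/R)\,ds=z_++O(R)$. For $h>0$ with $|\beta|+h\le1$, put
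\[
w=\chi_R(n\cdot x-(\beta-h)t)-2\chi_R(n\cdot x-\beta t)+\chi_R(n\cdot x-(\beta+h)t).
\]
Then $w=(ht-|n\cdot x-\beta t|)_++O(R)$. By \eqref{cons},
\[
\frac d{dt}\int we\,dx=I_{R,\beta-h}-2I_{R,\beta}+I_{R,\beta+h}.
\]
Integrate, divide by $t$, use \eqref{osc}, and let $R\to\infty$. This shows that the limit
\[
D(\beta,h)=\lim_{t\to\infty}\int\big(h-|n\cdot x/t-\beta|\big)_+\,e\,dx
\]
exists.

Let $\beta$ be a limit point of $n\cdot y_j(t)/t$. By \eqref{par}, $|\beta|<1$. A fixed ball about $y_j(t)$ carries $\int e_0\gtrsim1$. So \eqref{pos} gives $D(\beta,h)\ge c_1h$ for all small $h$, with $c_1>0$ independent of $\beta$ and $h$.

If the intervals $(\beta_i-h,\beta_i+h)$ are disjoint, then $\sum_iD(\beta_i,h)\le h\sup_t\int|e|$. Hence there are only finitely many limit points. The set of limit points of a bounded continuous function is an interval, so there is exactly one. Since $n$ was arbitrary, $y_j(t)/t$ converges.
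\end{proof}

\begin{proof}[Proof of Corollary~\ref{inv}]
The invariance properties are clear. Let $\vec u(t)\in\mathcal M$, with $u$ as in the definition of $\mathcal M$. By (b) and \eqref{par}, for each $s\ge0$ the state $\vec u(s)$ is within $C(r_1+e^{-cL_1})\ll r$ of $S(\theta(s))$, and $\theta(s)\in\Theta(L_1-1)$. Apply Theorem~\ref{main} at $\theta(t)$. It shows that the trapped data near $\vec u(t)$ form a $C^1$ submanifold of codimension $K$.

Every point of $\mathcal M$ is trapped. Conversely, take trapped data sufficiently near $\vec u(t)$ and solve backward for time $t$. By continuous dependence, this solution stays within $\delta$ of $\cS$ and ends at distance less than $r_1$ from $S(\Theta(L_1))$. So the data belong to $\mathcal M$. Hence $\mathcal M$ coincides near $\vec u(t)$ with that submanifold.
\end{proof}

\end{document}
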